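\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Et}{\widetilde{\mathbb{E}}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\g}{\gamma}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{The density of annihilating meteors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Balls centered at the points of a Poisson process in $\R^d$ move at unit speed in independent uniform directions and annihilate on contact. For every $d\ge2$ and every radius, the density at time $t$ is asymptotic to $1/(\kappa t)$, where $\kappa$ is the constant predicted by the Boltzmann equation. No dilution is assumed, and the result includes the critical case of the plane. A corollary is that the number of balls to pass over the origin by time $t$ is almost surely asymptotic to an explicit multiple of $\log t$.
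\end{abstract}

\maketitle

\section{Introduction}

The \emph{meteor model} starts with a ball of radius $\eps$ at each point of a unit intensity Poisson process in $\R^d$. Every ball picks a uniform direction and travels that way at unit speed. Two balls that touch are both removed. Benjamini, Foxall, Gurel-Gurevich, Junge and Kesten \cite{crw} raised this model as a less random relative of coalescing random walk (CRW), and conjectured that infinitely many meteors pass over the origin.

For CRW, site recurrence is decided by how fast the density decays. Lower bounds of order $1/t$ give recurrence on bounded degree graphs \cite{crw}, and Foxall, Hutchcroft and Junge \cite{fhj} carried this approach to unimodular random graphs. The sharp statement is that the density follows a mean-field equation $p'=-\kappa p^2$. This is due to Bramson and Griffeath \cite{bg} on $\Z^d$, $d\ge3$, and to Hermon, Li, Yao and Zhang \cite{hlyz} on transient unimodular transitive graphs. These results rest on duality with the voter model. Meteors have no such duality, are not monotone in the initial condition, and receive no new randomness after time $0$.

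Physicists call the model \emph{ballistic annihilation}, and they predict the same mean-field law \cite{krl,cdptw}. More generally, Piasecki, Trizac and Droz \cite{ptd} argued that the Boltzmann equation becomes exact at long times whenever $d\ge2$. The closest rigorous results in the literature are of three kinds.
\begin{enumerate}[label=(\roman*)]
\item On the line, some discrete velocity laws can be solved \cite{ef,hst}. For speeds $\pm1$ the density has order $t^{-1/2}$, so the mean-field law fails.
\item Matthies and Theil \cite{mt} derive the Boltzmann equation on bounded kinetic time intervals, in the limit where the gas becomes infinitely dilute.
\item Long-time behavior has been studied for the kinetic equation itself, as in \cite{abl}.
\end{enumerate}
We prove the mean-field law for the particle system, at every density and in every dimension in which it was predicted.

\subsection*{Definitions and theorem statement}
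Fix $d\ge2$ and $\eps>0$. By scaling, taking unit intensity loses no generality. A \emph{trajectory} $\g=(x,v)\in\R^d\times S^{d-1}$ has \emph{start} $x$ and position $\g(t)=x+tv$. Let $d\mu=dx\,dv$, where $dv$ is the uniform probability measure, and let $\omega$ be a Poisson process of intensity $\mu$. Its points are the meteors.

For $\g=(x,v)$ and $\g'=(x',w)$, the \emph{contact time} $\tau=\tau(\g,\g')$ is the first $t\geq0$ with $|\g(t)-\g'(t)|\le2\eps$, or $\infty$ if there is none. If the balls overlap initially, we instead put $\tau=|x-x'|-2\eps$. Contacts are processed in increasing order, and a contact annihilates its two meteors if both are still alive. So initial overlaps are resolved in pairs, closest first.

Say that a fixed trajectory $\g$ is \emph{free} at time $t$ if it is alive at time $t$ in the process started from $\omega\cup\{\g\}$. Let $\ph_t(\g)$ be the indicator of this event. Then $p(t)=\E\ph_t(\g)$ does not depend on $\g$, and is the density of meteors at time $t$. With $\alpha_{d-1}$ the volume of the unit ball of $\R^{d-1}$, set
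\[
m_d=\int|v-w|\,dw,\qquad \kappa=\alpha_{d-1}(2\eps)^{d-1}m_d .
\]

\begin{theorem}\label{thm:main}
For every $d\ge2$ and $\eps>0$, we have $t\,p(t)\to1/\kappa$ as $t\to\infty$.
\end{theorem}

For example, $p(t)\sim\pi/(16\eps t)$ in the plane. We obtain the theorem from an approximate Boltzmann equation. Write $a(t)=t\,p(t)$.

\begin{proposition}\label{prop:main}
We have $0<\limsup_{t\to\infty}a(t)<\infty$, and
\[
p(T)-p(2T)=\kappa\int_T^{2T}p(t)^2\,dt+o(1/T)\qquad\text{as }T\to\infty.
\]
\end{proposition}

The identity \eqref{eq:kin} below expresses the loss of density through the probability that two trajectories on a collision course are both free. We must show that this probability factorizes on average. Information travels at bounded speed, so distant trajectories are independent until a small fraction of their contact time. This gives the moment bounds of Section \ref{sec:mom}, but loses a constant factor. To remove the loss we separate spatial scales.

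Fine scales are handled in Section \ref{sec:fine}. We dominate the free trajectories by those free at a much earlier time, in the spirit of a pseudorandom majorant \cite{gt}. We then combine velocity averaging \cite{glps} with matrix concentration.

Coarse scales are handled in Section \ref{sec:coarse}. The number of survivors at time $t$ in a box of side $t$ has variance $O(t^d)$, while its squared mean should have order $t^{2d-2}$. This suffices for $d\ge3$. In the plane the two orders agree, and we adapt the argument of Aizenman and Wehr \cite{aw} for disordered spin systems. If the variance had order $t^2$, a slight tilt of the initial condition would leave a lasting excess of survivors. We show that tilted systems annihilate too efficiently for this.

Passing from the proposition to the theorem is elementary, and we do it first.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Summing over $T,2T,4T,\dots$ gives $a(t)=g(t)+o(1)$, where $g(t)=\kappa t\int_t^\infty p^2$. Hence $g$ is bounded and
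\[
t\,g'(t)=g-\kappa a^2=g(1-\kappa g)+o(1).
\]
Fix a small $\eta$ with $0<\eta<\limsup g$. At late times, $g$ increases at a rate bounded below in $\log t$ while it lies in $[\eta,1/\kappa-\eta]$. It decreases at such a rate while it exceeds $1/\kappa+\eta$. So $g$ eventually stays within $\eta$ of $1/\kappa$.
\end{proof}

In Section \ref{sec:visits} we deduce a sharp form of the recurrence conjectured in \cite{crw}.

\begin{corollary}\label{cor:visits}
Let $N_t$ be the number of meteors that have covered the origin by time $t$. Then $N_t/\log t\to 1/(2^{d-1}m_d)$ almost surely.
\end{corollary}

The limit does not depend on $\eps$. It is $\pi/8$ for $d=2$ and $3/16$ for $d=3$. Our proof gives no rate of convergence, and we do not treat random speeds.

\section{Establishing Proposition \ref{prop:main}}

Constants $c,C$ and those implicit in $\lesssim$ depend only on $d$ and $\eps$, unless we say otherwise. We write $\|\cdot\|_n$ for the $L^n$ norm of a random variable and $\|\cdot\|$ for an operator norm. We use the multivariate Mecke formula and the Poincar\'e inequality
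\[
\Var F\le\int\E\big(F(\omega\cup\{z\})-F(\omega)\big)^2d\mu(z)
\]
from \cite[Theorems 4.4 and 18.7]{lp}. We also use Rosenthal's inequality in the form of \cite[Theorem A.1]{cgt}: for independent positive semidefinite random $k\times k$ matrices $P_i$ and $n\ge1$,
\begin{equation}\label{eq:ros}
\Big\|\,\big\|\textstyle\sum_iP_i\big\|\,\Big\|_n\le C_n\Big(\big\|\sum_i\E P_i\big\|+\log(2+k)\,\big\|\max_i\|P_i\|\big\|_n\Big).
\end{equation}

\subsection{Chains and tilts}

Let $K(v,w,y)=((v-w)\cdot y/|y|)_+$. Parametrizing $\g'$ by its contact with $\g$ gives, for $J\subset(0,\infty)$ and $f\ge0$,
\begin{equation}\label{eq:flux}
\int_{\tau(\g,\g')\in J}f(\g')\,d\mu(\g')=\int_Jdt\int dw\int_{|y|=2\eps}K(v,w,y)\,f(\g(t)+y-tw,w)\,dy .
\end{equation}
Since $\iint K\,dy\,dw=\kappa$, we have $\mu\{\tau(\g,\cdot)\le t\}=\kappa_0+\kappa t$, where $\kappa_0$ is the volume of a ball of radius $2\eps$.

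The planar case requires perturbed initial conditions. Let $u\ge1$, and tile $\R^d$ by equal cubes of side at most $\sqrt u$, called \emph{cells}. A \emph{$u$-tilt} is a law with density $\rho=\prod_i\rho_i$ with respect to the law of $\omega$. Here $\rho_i$ depends only on the meteors starting in cell $i$, all but finitely many $\rho_i$ equal $1$, and
\[
\E\rho_i=1,\qquad \tfrac12\le\rho_i\le\tfrac32,\qquad \Var\rho_i\le u^{-d}\operatorname{vol}(i).
\]
We write $\Et$ for expectation under a tilt. The Poisson law is itself a $u$-tilt for every $u$. Tilts have three useful properties. The cells remain independent. Adding a point changes $\rho$ by a factor in $[1/3,3]$, so the $n$-point Mecke formula holds up to a factor $3^{\pm n}$. Finally, $\E\rho_i^n\le1+C_n\Var\rho_i$, so the product of the $\rho_i$ over a region of volume $O(u^d)$ has bounded moments of every order.

A \emph{chain from $\g$ up to time $t$} is a sequence of distinct trajectories $\g=\g_0,\g_1,\dots,\g_n$, with $\g_1,\dots,\g_n\in\omega$, whose successive contact times are monotone and at most $t$. Accordingly, it is \emph{ascending} or \emph{descending}. Counting such chains is a standard device \cite{hm}.

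\begin{lemma}\label{lem:basic}
There is a constant $\Lambda$ such that, under any tilt, the process is almost surely well defined and satisfies the following.
\begin{enumerate}[label=(\roman*)]
\item Let $R\ge\Lambda t$. With probability at least $1-Ce^{-R/\Lambda}$, all members of chains from $\g$ up to time $t$ start within distance $R$ of $\g(0)$. If this holds for the descending chains, then deleting meteors that start farther away does not affect $\ph_t(\g)$.
\item Deleting meteors that are alive at time $t$ does not affect annihilations up to time $t$. Deleting both members of an annihilated pair affects no other annihilation.
\item If two configurations differ in finitely many meteors, then the size of the symmetric difference between their sets of alive meteors is nonincreasing in time. Each of its elements is reached by an ascending chain from an initial difference.
\end{enumerate}
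\end{lemma}

\begin{proof}
The expected number of chains of length $n$ is at most $2\cdot3^n(\kappa_0+\kappa t)^n/n!$, and $|\g_n(0)-\g(0)|\le2t+2\eps n$. Taking $n=\lceil R/4\eps\rceil$ and $\Lambda$ large gives the bound in (i).

A contact is an annihilation exactly when no earlier contact of either of its meteors is one. Unwinding this recursion involves only descending chains, so it terminates. This defines the process and completes (i). After the deletions in (ii), the remaining annihilations still satisfy the recursion.

For (iii), the two processes treat a contact differently only if one of its meteors is in the symmetric difference. That meteor then leaves the difference, and at most one other enters. Tracing these changes backwards gives the ascending chains. There are finitely many of them up to any given time.
\end{proof}

A \emph{localization} of $\ph_s(\g)$ is its value computed from the meteors starting in a fixed region that contains the ball of radius $\Lambda s$ about $\g(0)$. It differs from $\ph_s(\g)$ with probability at most $Ce^{-s}$.

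By (ii), two trajectories that have not yet had their contact are both alive in $\omega\cup\{\g,\g'\}$ exactly when both are free. So the Mecke formula gives, for $0\le t_1<t_2$,
\begin{equation}\label{eq:kin}
p(t_1)-p(t_2)=\int_{t_1<\tau\le t_2}\E\big[\ph_{\tau-}(\g)\ph_{\tau-}(\g')\big]\,d\mu(\g').
\end{equation}

The next proof follows the one given by Holroyd, Pemantle, Peres and Schramm for stable matchings \cite[Theorem 5(i)]{hpps}.

\begin{lemma}\label{lem:inf}
$\int_0^\infty p(t)\,dt=\infty$.
\end{lemma}

\begin{proof}
Suppose not. Then $p(\infty)=0$, so every meteor is eventually annihilated. Fix $\g$ and run the process from $\omega$ alone. The expected number of meteors that are alive just before their contact time with $\g$ is at most $\kappa_0+\kappa\int p<\infty$. Delete these meteors and their partners. By Lemma \ref{lem:basic}(ii), $\g$ is free forever in what remains. By the Mecke formula, a null set of configurations almost surely cannot be reached from $\omega$ by deleting finitely many points. Hence $p(\infty)>0$, a contradiction.
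\end{proof}

\subsection{Moment bounds}\label{sec:mom}

For $s\ge1$ put
\[
A(s)=\sup_{1\le\ell\le s}(\ell/s)^{1/16}\big(a(\ell)+1/\ell\big),\qquad A^*(s)=1+\sup_{t\le s}a(t).
\]
Then $s^{-1/16}\le A(s)\le A^*(s)$. For a measure $\nu$ on trajectories, let $\nu(\ell)$ be the supremum of the mass it gives to trajectories starting in one cube of side $\ell$.

\begin{lemma}\label{lem:mom}
Let $\nu$ be carried by trajectories starting in a cube of side $O(s)$, and suppose $\nu(\ell)\le m(\ell/s)^{9/8}$ for $1\le\ell\le s$. Then
\[
\Big\|\int\ph_s\,d\nu\Big\|_n\le C_n\,m\,A(s)/s\qquad\text{for every }n.
\]
This also holds for localizations of $\ph_s$, and under any $u$-tilt with $u\ge s$.
\end{lemma}

\begin{proof}
Normalize so that $m=s^{9/8}$, and assume $n\ge64d$. Let $F(\ell)$ be the supremum of $\|\int\ph_\ell\,d\nu|_Q\|_n$ over cubes $Q$ of side $\ell$, where $\nu|_Q$ is the restriction to starts in $Q$.

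For $\ell\ge M$, split $Q$ into $M^d$ subcubes, bound $\ph_\ell$ by $\ph_{\ell/M}$, and localize. The subcubes fall into $O(1)$ classes, within each of which their contributions are independent. The scalar case of \eqref{eq:ros} gives
\[
F(\ell)\le C_nM^{d/n}F(\ell/M)+C_{n,M}\,\ell^{9/8}\big(p(\ell/M)+e^{-\ell/Mn}\big).
\]
Fix $M$ with $C_nM^{d/n}\le M^{1/32}$. The last term is at most $C_n'\ell^{1/8}(s/\ell)^{1/16}A(s)$. Iterating from $\ell=s$ until $\ell<M$, where $F$ is bounded, gives
\[
F(s)\le C_n''s^{1/8}A(s)\sum_{j\ge0}M^{-j/32},
\]
as required.

Localizing changes the $L^n$ norm by at most $Cme^{-s/n}$. A localization of radius $O(s)$ depends on a region of volume $O(u^d)$. So the Cauchy--Schwarz inequality bounds its tilted $L^n$ norm by a constant times its untilted $L^{2n}$ norm.
\end{proof}

We need one geometric fact. Fix $\g'=(x',w)$, a start $x$, and $h,\theta>0$. Then
\begin{equation}\label{eq:cap}
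\operatorname{diam}\Big\{v:\ |v-w|\ge\theta,\ \min_{t\in[T,2T]}|x+tv-\g'(t)|\le h\Big\}\lesssim\frac h{T\theta}.
\end{equation}
Indeed, $t(v-w)$ is within $h$ of $x'-x$ and has length at least $T\theta$. This determines $e=(v-w)/|v-w|$ up to $O(h/T\theta)$, and $v=w-2(w\cdot e)e$.

\begin{lemma}\label{lem:angle}
For $T$ large and $0<\theta\le2$,
\[
\int_{\tau\in[T,2T],\ |v-w|\le\theta}\E\big[\ph_T(\g)\ph_T(\g')\big]\,d\mu(\g')\lesssim\theta^{1/4}A(T)^2/T .
\]
\end{lemma}

\begin{proof}
If $\theta T=O(1)$, the region has measure $O(T\theta^d)=O(\theta)$. The integral is then $O(\theta A(T)/T)$, which suffices because $\theta^{3/4}\lesssim A(T)$. Summing over dyadic ranges, it remains to treat $\theta/2<|v-w|\le\theta$ when $R=\theta T$ is large.

Let $\nu$ be the restriction of $\mu$ to this set of $\g'$. Their starts are at distance between $R/4$ and $3R$ from $\g(0)$. For $\ell\le R$, \eqref{eq:flux} gives $\nu(\ell)\lesssim\theta T(\ell/T)^{d-1}\le\theta\ell$, while \eqref{eq:cap} gives $\nu(\ell)\lesssim\ell^dR^{1-d}\le\ell^2/R$. Interpolating,
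\[
\nu(\ell)\lesssim\theta^{7/8}R\,(\ell/R)^{9/8}.
\]
Let $s=R/(10\Lambda)$ and $X=\int\ph_s\,d\nu$. By Lemma \ref{lem:mom}, $\|X\|_2\lesssim\theta^{7/8}A(s)$. After localization $X$ is independent of $\ph_s(\g)$, so
\[
\E[\ph_s(\g)X^2]\lesssim p(s)\|X\|_2^2+(\theta R)^2e^{-s}\lesssim\theta^{7/4}A(s)^3/s .
\]
Since $A(s)\lesssim\theta^{-1/16}A(T)$, the integral is at most
\[
\E[\ph_T(\g)X]\le p(T)^{1/2}\,\E[\ph_s(\g)X^2]^{1/2}\lesssim\theta^{9/32}A(T)^2/T.\qedhere
\]
\end{proof}

\subsection{Fine scales}\label{sec:fine}

Let $\delta$ be a small negative power of $2$. Partition $S^{d-1}$ into finitely many sets of diameter at most $\delta$, called \emph{caps}, and let $|V|$ be the measure of a cap $V$. Two caps are \emph{separated} if their distance is at least $20d\delta$.

A \emph{box} is a space-time cube $\Omega=Q\times J$ of side $\delta T$ with $J\subset[T,2T]$. For $r=2^{-j}\delta T$, subdivide $\Omega$ into cubes of side $r$. Let $\Pi_r$ be the orthogonal projection in $L^2(\Omega)$ that averages over these cubes. For a function $f$ on trajectories, put
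\[
f_V(x,t)=\int_Vf(x-tv,v)\,dv .
\]

\begin{proposition}\label{prop:fine}
Let $T$ be large in terms of $\delta$, and let $T^{3/4}\le u\le T$. Let $V,W$ be separated and $|y|\le2\eps$. Take $f=\ph_t$ with $t\ge T$, and $f'(x,w)=f(x+y,w)$. Under any $u$-tilt, for $r\le u$,
\[
\Et\,\big|\langle f_V,f'_W\rangle-\langle\Pi_rf_V,\Pi_rf'_W\rangle\big|\le C_\delta\,|\Omega|\,\Big(\frac{A^*(T)}u\Big)^2\Big(\frac rT\Big)^{1/30}.
\]
\end{proposition}

\begin{proof}
In this proof constants may depend on $\delta$. Write $A=A^*(T)$ and $\lambda=T/u$. The projections $D=\Pi_r-\Pi_{2r}$ for different $r$ are orthogonal. So it suffices to bound $\Et|\langle Df_V,Df'_W\rangle|$ by the right-hand side for each $r\le\min(u,\delta T/2)$, and then sum. Put $N=T/r\ge\lambda$.

\emph{Step 1: reduction to an operator norm.}
For $g\in L^2(\Omega)$, extended by zero, let $Lg(\g)=\int_Jg(\g(t),t)\,dt$. Then $f_V=L^*(f\1_{v\in V})$ on $\Omega$. For a $\{0,1\}$-valued function $\psi$ on trajectories, let
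\[
S[\psi]=DL^*\psi LD.
\]
This is a positive semidefinite operator on the range of $D$, which has dimension $O(N^{d+1})$.

Restrict $f$ and $f'$ to the trajectories that meet $\Omega$ and have direction in $V$ and $W$ respectively. If $f\le\psi$ and $f'\le\psi'$, then
\begin{equation}\label{eq:op}
|\langle Df_V,Df'_W\rangle|\le\Big(\int f\,d\mu\int f'\,d\mu\Big)^{1/2}\,\big\|S[\psi]^{1/2}S[\psi']^{1/2}\big\|,
\end{equation}
because the last factor equals $\|\psi LDL^*\psi'\|$. Apply Lemma \ref{lem:mom} to $\ph_u$ on $O(\lambda^d)$ cubes of side $u$. This shows that the two integrals have $L^2$ norm $O(T^dA/u)$. It is therefore enough to choose $\psi,\psi'$ for which the last factor has $L^2$ norm $O(A\lambda N^{-1/30})$.

\emph{Step 2: velocity averaging.} We claim that
\begin{equation}\label{eq:avg}
\|S[1]\|=\|DL^*\|^2\lesssim TN^{-1/2}.
\end{equation}
For $h\in L^2(\mu)$ let $F(x,t)=\int h(x-tv,v)\,dv$. Then $\|DF\|^2$ is at most a constant times the supremum of $\|F(\cdot+k)-F\|^2_{L^2(\R^d\times J)}$ over space-time shifts $|k|\le Cr$.

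The Fourier transform in $x$ of this difference is $\int\beta(v)e^{-itv\cdot\xi}dv$, where $|\beta(v)|\lesssim\min(1,r|\xi|)\,|\hat h(\xi,v)|$. Bound $\1_J$ by a nonnegative function of integral $O(T)$ whose Fourier transform is supported in $[-1/T,1/T]$. This gives
\[
\int_J\Big|\int\beta(v)e^{-itv\cdot\xi}dv\Big|^2dt\lesssim T\iint_{|(v-w)\cdot\xi|\le1/T}|\beta(v)\beta(w)|\,dv\,dw\lesssim\frac{T}{(T|\xi|)^{1/2}}\int|\beta|^2,
\]
since a slab of width $\eta$ meets the sphere in measure $O(\eta^{1/2})$. Now \eqref{eq:avg} follows from $\min(1,r|\xi|)^2(T|\xi|)^{-1/2}\le N^{-1/2}$.

If $N\ge T^4$ we take $\psi=\psi'=1$ and are done. Assume from now on that $N<T^4$.

\emph{Step 3: the majorant.}
Let $s=c_\delta uN^{-1/20}$ with $c_\delta$ small, so that $s\gtrsim T^{11/20}$. Tile $\R^d$ by cubes $b$ of side $s$. Let $\psi_b$ be $\ph_s$, restricted to the trajectories that start in $b$, have direction in $V$ and meet $\Omega$, and localized to the cells within distance $O(s)$ of $b$. Define $\psi'_b$ similarly, using $W$ and the shift by $y$. Put $\psi=\sum\psi_b$, $S_b=S[\psi_b]$ and $S=\sum S_b$, and likewise with primes. There are $N^{O(1)}$ nonzero terms.

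The inequalities $f\le\psi$ and $f'\le\psi'$ fail only on sets of expected measure $O(T^de^{-s})$. By \eqref{eq:avg}, these sets contribute $O(T^{d+1}e^{-s/2})$ to the expectation of \eqref{eq:op}, which is negligible. Since $V$ and $W$ are separated, the starts in the two families are at least $\delta T$ apart. So $(S_b)$ is independent of $(S'_b)$. Each family splits into $O(1)$ classes of independent operators, and we apply \eqref{eq:ros} class by class.

Write $X\preceq Y$ if $\|X\|_n\le C_{n,\eta}N^\eta Y$ for all $n$ and all $\eta>0$. This relation survives taking a maximum of $N^{O(1)}$ variables. We prove the following estimates, which hold equally with the two families exchanged:
\begin{equation}\label{eq:three}
\|S_b\|\preceq AN^{1/8},\qquad\|\Et S\|\preceq A\lambda N^{-9/20},\qquad\big\|S_b^{1/2}(S'_{b'})^{1/2}\big\|\preceq AN^{-1/20}.
\end{equation}

For the first, let $g$ take the value $g_q$ on each $r$-cube $q$. Then $|Lg(\g)|^2\lesssim Tr\sum g_q^2$, where the sum is over the cubes met by $\g$. Hence
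\[
\|S_b\|\lesssim T\max_q\int\psi_b\,d\nu_q,\qquad\nu_q=r^{-d}\mu|_{\{\g\text{ meets }q\}} .
\]
The trajectories meeting $q$ start within $O(r)$ of a sphere of radius comparable to $T$. Given the start, their direction is determined up to $O(r/T)$. Thus
\[
\nu_q(\ell)\lesssim(\ell/T)^{d-1}\min(1,\ell/r)\le N^{1/8}(\ell/T)^{9/8},
\]
and Lemma \ref{lem:mom} gives $\int\psi_b\,d\nu_q\preceq N^{1/8}A/T$.

For the second, without the tilt we have $\E\psi\lesssim A/s$. So $\|\E S\|\lesssim(A/s)TN^{-1/2}\lesssim A\lambda N^{-9/20}$ by \eqref{eq:avg}. Let $\rho^b$ be the density of the tilt on the cells that determine $S_b$. As operators,
\[
\Et S_b\le N^\eta\,\E S_b+\E\big[\rho^b\1_{\rho^b>N^\eta}\|S_b\|\big]\,I .
\]
All moments of $\rho^b$ are bounded. By the first estimate, the last term is therefore $O(AN^{-k})$ for every $k$. Now sum over $b$.

For the third, the norm equals $\|\psi_bLDL^*\psi'_{b'}\|$. The kernel of $D$ is at most $r^{-d-1}$ in absolute value, and vanishes unless its arguments share a $2r$-cube. Since $|v-w|\ge\delta$, the kernel of $LDL^*$ is bounded in absolute value by
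\[
Cr^{1-d}\,\1\big\{|\g(t)-\g'(t)|\le Cr\text{ for some }t\in J\big\}.
\]
Fix $\g'$, and let $\nu$ be the measure with this density on trajectories $\g$ with $v\in V$. By \eqref{eq:cap}, $\nu(\ell)\lesssim\ell^dT^{1-d}\le(s^2/T)(\ell/s)^{9/8}$ for $\ell\le s$. So $\int\psi_b\,d\nu\preceq As/T\le AN^{-1/20}$. After enlarging $C$, the supremum over $\g'$ reduces to a maximum over a net of $N^{O(1)}$ trajectories. The same holds with $\g$ and $\g'$ exchanged, and Schur's test completes the proof of \eqref{eq:three}.

\emph{Step 4: conclusion.}
We apply \eqref{eq:ros} three times. First, $\|S'\|\preceq A\lambda N^{1/8}$. Second, conditioning on $S_b$ and summing over $b'$,
\[
\|S_b^{1/2}S'S_b^{1/2}\|\preceq AN^{1/8}\cdot A\lambda N^{-9/20}+A^2N^{-1/10}\lesssim A^2\lambda N^{-1/10}.
\]
This norm equals $\|(S')^{1/2}S_b(S')^{1/2}\|$. Third, conditioning on $S'$ and summing over $b$,
\[
\|(S')^{1/2}S(S')^{1/2}\|\preceq A\lambda N^{1/8}\cdot A\lambda N^{-9/20}+A^2\lambda N^{-1/10}\lesssim A^2\lambda^2N^{-1/10}.
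\]
Hence $\|S^{1/2}(S')^{1/2}\|\preceq A\lambda N^{-1/20}$, which is more than Step 1 requires.
\end{proof}

\subsection{Coarse scales}\label{sec:coarse}

Consider functions $0\le h\le1$ supported on trajectories that start in a ball of radius $4t$. Put
\[
X=\sum_{\g\in\omega\text{ alive at time }t}h(\g),\qquad\mathcal V(t)=\sup_h\Var\int\ph_t\,h\,d\mu .
\]
By Lemma \ref{lem:basic}(iii), adding a meteor $z$ changes $X$ by at most $1$. By (i), the probability of a change decays exponentially once $z$ starts farther than $Ct$ from the ball. So for $t\ge1$,
\begin{equation}\label{eq:dir}
\Var X\le\int\E\big(X(\omega\cup\{z\})-X(\omega)\big)^2d\mu(z)\lesssim t^d .
\end{equation}

By the Mecke formula, $X$ and $\int\ph_th\,d\mu$ have the same mean. Moreover, $\E X^2$ is at least the part of $\E(\int\ph_th\,d\mu)^2$ that comes from pairs with $\tau>t$. Split the remaining pairs at a time $t_0\le t$, and use \eqref{eq:kin} for those with $\tau>t_0$. This gives
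\begin{equation}\label{eq:var}
\mathcal V(t)\le\sup_h\Var X+Ct^d\big((\kappa_0+\kappa t_0)p(t)+p(t_0)\big).
\end{equation}
Taking $t_0=0$ shows that $\mathcal V(t)\lesssim t^d$.

Now let $V,W,y,\Omega,f,f'$ be as in Proposition \ref{prop:fine}, with $t\in[T,2T]$ and no tilt. Put $Z_t(y)=\E\langle f_V,f'_W\rangle/|\Omega|$. Each value of $\Pi_rf_V$ has the form $r^{-d}\int\ph_th\,d\mu$ and has mean $|V|p(t)$, and similarly for $\Pi_rf_W'$. Taking $u=T$ and $r=\eta T$ in the proposition gives
\begin{equation}\label{eq:fact}
\big|Z_t(y)-|V||W|p(t)^2\big|\le C_\delta\,\eta^{1/30}\frac{A^*(T)^2}{T^2}+\frac{\mathcal V(t)}{(\eta T)^{2d}} .
\end{equation}

Average \eqref{eq:kin} over $v$, and let $I(J,V,W)$ be the part with $\tau\in J=[t_1,t_2]$, $v\in V$ and $w\in W$. By \eqref{eq:flux} and the monotonicity of $\ph_t$ in $t$,
\begin{equation}\label{eq:sand}
\int_{|y|=2\eps}\Big(\inf_{V\times W}K\Big)Z_{t_2}(y)\,dy\le\frac{I(J,V,W)}{\delta T}\le\int_{|y|=2\eps}\Big(\sup_{V\times W}K\Big)Z_{t_1}(y)\,dy .
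\end{equation}
For separated caps, $\int\inf_{V\times W}K\,dy>0$.

\begin{lemma}\label{lem:bdd}
The function $a$ is bounded.
\end{lemma}

\begin{proof}
Fix $\delta$ and one pair of separated caps of positive measure. Since $p(T)\ge I(J,V,W)$, the bounds \eqref{eq:fact} and \eqref{eq:sand}, together with $\mathcal V(t)\lesssim t^d$, give
\[
a(2T)^2\le Ca(T)+C\eta^{1/30}A^*(T)^2+C_\eta
\]
for large $T$. Fixing $\eta$ small, we get $a(2T)\le A^*(T)/2+C$. Thus $A^*(2T)\le A^*(2T)/2+C'$.
\end{proof}

A $u$-tilt can create an anisotropic population of density about $1/u$ at time $u$. The next lemma shows that this population cannot persist.

\begin{lemma}\label{lem:tilt}
For each $\zeta>0$ there is a $\lambda$ such that the following holds for all large $u$, with $T=\lambda u$. Under any $u$-tilt, the expected number of meteors that start in a given cube of side $T$ and are alive at time $2T$ is at most $\zeta T^d/u$.
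\end{lemma}

\begin{proof}
Fix $\delta$ and let $\lambda\ge1/\delta$. Take $f=\ph_{2T}$, any box $\Omega$, and $r=2^{-j}\delta T\in(u/2,u]$. Put $z_V=\Pi_rf_V$ and $z=\sum_Vz_V$. Terms $o(\cdot)$ refer to $u\to\infty$.

Apply Lemma \ref{lem:mom} to $\ph_u$ for each fixed direction, and use Minkowski's inequality. This gives $\|z_V\|_2\lesssim|V|/u$ at every point of $\Omega$, with a constant independent of $\delta$. So the pairs of caps that are not separated contribute $O(\delta/u^2)$ to $\Et z^2$.

Let $V,W$ be separated. Use \eqref{eq:flux}, and then the Mecke formula for the tilt. The quantity
\[
\int_{|y|=2\eps}\Big(\inf_{V\times W}K\Big)\,\Et\langle f_V,f'_W\rangle\,dy
\]
is at most $9$ times the expected number of meteors annihilated while their center is in $\Omega$. These meteors start within $2T$ of $Q$ and are alive at time $u$. By Lemma \ref{lem:mom}, their expected number is $O(T^d/u)$. So for some $y$ we have $\Et\langle f_V,f'_W\rangle\le C_\delta|\Omega|/(\lambda u^2)$.

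The shift by $y$ affects only a boundary layer of each $r$-cube. Therefore $|\Pi_rf'_W-z_W|$ is $O(1/u)$, and its mean is $O(u^{-1}\sup_\g\Et\ph_u(\g))$. By localization and the Cauchy--Schwarz inequality, $\Et\ph_u(\g)\lesssim p(u)^{1/2}+e^{-u}\to0$. Hence $\|\Pi_rf'_W-z_W\|_2=o(1/u)$. Proposition \ref{prop:fine} now yields
\[
\frac1{|\Omega|}\,\Et\int_\Omega z^2\le\frac{C\delta+C_\delta\lambda^{-1/30}+o(1)}{u^2}.
\]
Choosing $\delta$ small and then $\lambda$ large, we can make $u\,|\Omega|^{-1}\Et\int_\Omega z$ as small as we like.

Finally, $\int_\Omega z$ is the integral of $\ph_{2T}(\g)$ against the time that $\g$ spends in $\Omega$. Fix $J$, and sum over boxes whose spatial parts tile the concentric cube of side $5T$. Every trajectory starting in the given cube spends all of $J$ in their union. So $\Et\int\ph_{2T}\,d\mu$ over these trajectories is an arbitrarily small multiple of $T^d/u$. The expected number of survivors is at most three times as large.
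\end{proof}

\begin{proposition}\label{prop:var}
For every $d\ge2$, we have $\mathcal V(t)=o(t^{2d-2})$.
\end{proposition}

\begin{proof}
For $d\ge3$ this follows from $\mathcal V(t)\lesssim t^d$. Let $d=2$. By \eqref{eq:var} and $p(t)\to0$, it suffices to show that $\Var X=o(t^2)$ uniformly in $h$.

For $R$ a power of $2$, let
\[
\mathcal E(R)=\sum_B\E\Var(X\mid\omega\text{ outside }B),
\]
where $B$ runs over the dyadic squares of side $R$. The Efron--Stein inequality and the Poincar\'e inequality in each square give $\Var X\le\mathcal E(R)\lesssim t^2$, as in \eqref{eq:dir}. Squares farther than $Ct$ from the support of $h$ contribute $o(1)$.

\emph{Step 1: the additive part.}
Let $\ell<R$ be a power of $2$. Fix $B$, and split it into cells $i$ of side $\ell$. Condition on $\omega$ outside $B$, and let $G$ be $X$ minus its conditional mean. Write the orthogonal (Hoeffding) decomposition of $G$ over the cells as
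\[
G=\sum_iG_i+H .
\]
Here $G_i$ is the conditional expectation given cell $i$, and $H$ collects the terms that involve two or more cells.

A term involving $k$ cells is counted $k$ times in $\mathcal E(\ell)$ and once in $\mathcal E(R)$. So, with $g_B^2=\E H^2$ averaged also over the outside,
\begin{equation}\label{eq:deficit}
\sum_Bg_B^2\le\mathcal E(\ell)-\mathcal E(R).
\end{equation}
We claim that for each small $\zeta>0$ there is a $C_\zeta$ with the following property. If $R$ is large in terms of $\ell$ and $\zeta$, and $t\ge R$, then
\begin{equation}\label{eq:claim}
\E\Var(X\mid\omega\text{ outside }B)\le C\zeta R^2+C_\zeta R\,g_B+g_B^2 .
\end{equation}

\emph{Step 2: tilting along the additive part.}
Take $\lambda$ from Lemma \ref{lem:tilt}, and put $T=\zeta R$ and $u=T/\lambda$. Let $B^\circ$ be the union of the cells at distance at least $4\Lambda T$ from the complement of $B$.

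Adding a meteor changes $G_i$ by at most $1$. Hence $\Var G_i\le\ell^2$, and $|G_i|$ is at most $\ell^2$ plus the number of meteors starting in cell $i$. Truncate $G_i$ at a large level depending only on $\ell$ and $\zeta$, and recenter. The result is a bounded variable $Y_i$ with
\[
\E Y_i=0,\qquad\Var Y_i\le\ell^2,\qquad\E[Y_iG_i]\ge\Var G_i-\zeta\ell^2 .
\]
Let $\rho_i=1+Y_i/u$ for the cells in $B^\circ$, and $\rho_i=1$ otherwise. For large $R$ this is a $u$-tilt, and $\|\rho\|_4\le C_\zeta$. The area of $B\setminus B^\circ$ is $O(\zeta R^2)$. So, still conditionally on the outside,
\begin{equation}\label{eq:lower}
\Et G\ge\frac1u\Big(\sum_i\Var G_i-C\zeta R^2\Big)-C_\zeta\|H\|_2 .
\end{equation}

\emph{Step 3: the tilt has little effect.}
We have $\Et G=\E[X(\tilde\omega)-X(\omega)]$, where $\tilde\omega$ is tilted, $\omega$ is not, and the two agree outside $B^\circ$. By Lemma \ref{lem:basic}(iii), $|X(\tilde\omega)-X(\omega)|$ is at most the number of meteors alive in exactly one of the two processes at time $2T$.

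Call a configuration \emph{good} if, for every meteor $\g$, all members of descending chains from $\g$ up to time $2T$ start at distance less than $\max\{2\Lambda T,\operatorname{dist}(\g(0),B^\circ)\}$ from $\g(0)$. Let $U$ count the meteors that start within $2\Lambda T$ of $B^\circ$ and are alive at time $2T$ in the process run from the meteors starting in $B$ alone. If both configurations are good, then meteors starting farther from $B^\circ$ have the same status in both, and so
\[
|X(\tilde\omega)-X(\omega)|\le U(\tilde\omega)+U(\omega).
\]
By Lemma \ref{lem:basic}(i) and the bound on $\|\rho\|_4$, each configuration is good except with probability exponentially small in $R$, after averaging over the outside. The difference of $X$ is always at most the number of meteors starting in $B^\circ$ in the two configurations. So the exceptional event contributes $o(1)$ as $R\to\infty$.

The variable $U$ depends only on the inside of $B$. To compute its mean we may thus supply a fresh Poisson outside, which changes the number of survivors it counts by $o(1)$ in mean. Lemma \ref{lem:tilt} then applies to both laws on $O(R^2/T^2)$ squares of side $T$. It shows that $U(\tilde\omega)$ and $U(\omega)$ have conditional mean $O(\zeta R^2/u)$. Compare this with \eqref{eq:lower}, multiply by $u\le R$, and average over the outside. Since $\Var G=\sum_i\Var G_i+\|H\|_2^2$, we obtain \eqref{eq:claim}.

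\emph{Step 4: choosing the scale.}
Sum \eqref{eq:claim} over the $O(t^2/R^2)$ squares near the support of $h$. With $\Delta=\mathcal E(\ell)-\mathcal E(R)$, the Cauchy--Schwarz inequality and \eqref{eq:deficit} give
\[
\Var X\le\mathcal E(R)\le C\zeta t^2+C_\zeta'\,t\sqrt\Delta+\Delta+o(1).
\]
Given $k$, fix scales $\ell_0<\dots<\ell_k$ so that \eqref{eq:claim} applies to each consecutive pair. For $t\ge\ell_k$, one of these pairs has $\Delta\le\mathcal E(\ell_0)/k\lesssim t^2/k$. Let $t\to\infty$, then $k\to\infty$, and finally $\zeta\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

The function $a$ is bounded by Lemma \ref{lem:bdd}. Fix $\delta$, and let $T\to\infty$ and then $\eta\to0$ in \eqref{eq:fact}. By Proposition \ref{prop:var},
\[
Z_t(y)=|V||W|p(t)^2+o(T^{-2}),
\]
uniformly over separated caps, boxes, $y$ and $t\in[T,2T]$.

Sum \eqref{eq:sand} over the separated pairs of caps and over $1/\delta$ intervals $J$ that tile $[T,2T]$. The sum of $|V||W|\int\sup_{V\times W}K\,dy$ over separated pairs is $\kappa+O(\delta)$, and the same is true with the infimum. Since $p$ is monotone, the Riemann sums for $\int_T^{2T}p^2$ have error $O(\delta/T)$. By Lemma \ref{lem:angle}, the pairs that are not separated contribute $O(\delta^{1/4}/T)$. Therefore
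\[
p(T)-p(2T)=\kappa\int_T^{2T}p^2+O(\delta^{1/4}/T)+o(1/T),
\]
and $\delta$ is arbitrary.

It remains to rule out $a(t)\to0$. Put $a_k=a(2^k)$. Lemma \ref{lem:angle} with $\theta=2$ gives $p(T)-p(2T)\lesssim A(T)^2/T$. Using this and the monotonicity of $p$,
\[
a_k\lesssim\sum_{j\ge k}2^{k-j}A(2^j)^2,\qquad A(2^j)^2\lesssim\sum_{i\le j}2^{(i-j)/8}(a_i+2^{-i})^2 .
\]
Hence $\sum_kz^ka_k\le C+C\sum_kz^ka_k^2$, uniformly in $z\in(3/4,1)$, and both sides are finite. If $a_k\to0$, we can absorb all but finitely many terms on the right into the left. Letting $z\to1$ then gives $\sum a_k<\infty$. This means that $\int p<\infty$, contradicting Lemma \ref{lem:inf}.\qed

\section{Establishing Corollary \ref{cor:visits}}\label{sec:visits}

The trajectories that first cover the origin at time $t>0$ are those of the form $(e-tv,v)$ with $|e|=\eps$ and $e\cdot v<0$. In these coordinates $\mu$ is $\beta\,dt$ times a probability measure on $(e,v)$, where $\beta=\alpha_{d-1}\eps^{d-1}$. By Theorem \ref{thm:main},
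\[
\E N_t=O(1)+\beta\int_0^tp\sim\frac\beta\kappa\log t=\frac{\log t}{2^{d-1}m_d}.
\]
Let $M_j(x)$ count the meteors that first cover $x$ during $(2^j,2^{j+1}]$, and write $M_j=M_j(0)$. The relevant trajectories have $\nu(\ell)\lesssim\ell^d2^{j(1-d)}$ for large $j$. So the Mecke formula and Lemmas \ref{lem:basic}(ii) and \ref{lem:mom} give $\E M_j^2\lesssim1$. We claim that
\begin{equation}\label{eq:cov}
\Cov(M_j,M_k)\lesssim2^{-(k-j)/4}\qquad\text{for }j\le k .
\end{equation}

We may assume that $k-j$ is large. A meteor counted by $M_k$ can be deleted without changing $M_j$. Apply the Mecke formula and translate space by $tv$. With $\g=(e,v)$, the covariance is $\beta$ times the average over $(e,v)$ of
\[
\E\int_{2^k}^{2^{k+1}}\ph_t(\g)\big(M_j(tv)-\E M_j\big)\,dt\le\E[\ph_{2^k}(\g)\,Y],
\]
where
\[
Y=\sup_{2^k\le t'\le2^{k+1}}\Big|\int_{2^k}^{t'}\big(M_j(tv)-\E M_j\big)\,dt\Big| .
\]
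The inequality holds because $\ph_t(\g)$ is the indicator of an initial interval of times.

Let $R=2^{(j+k)/2}$, and compute each $M_j(x)$ from the meteors starting within $R$ of $x$. By Lemma \ref{lem:basic}(i), the resulting error is exponentially small in $R\ge2^{k/2}$. The integrals over alternate intervals of length $3R$ are then independent, so Doob's inequality gives $\E Y\lesssim(2^kR)^{1/2}$. Also, $Y$ is now independent of a localization of $\ph_{c2^k}(\g)$. Hence $\E[\ph_{2^k}(\g)Y]\lesssim2^{-k}(2^kR)^{1/2}$, which proves \eqref{eq:cov}.

It follows that $\Var N_{2^n}=O(n)$. Chebyshev's inequality and the Borel--Cantelli lemma give almost sure convergence along $t=2^{n^2}$. Since $N_t$ is nondecreasing, this extends to all $t$.\qed

\end{document}
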